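\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\renewcommand{\div}{\operatorname{div}}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\mathbf e}
\newcommand{\les}{\lesssim}
\newcommand{\na}{\nabla}

\title{Collisions, Rebounds and Non-Uniqueness for a Ball in a Compressible Navier-Stokes Fluid under Non-Slip Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A ball moving in a viscous incompressible fluid under non-slip conditions never reaches a flat wall. We show that this fails for the 3D isentropic compressible Navier-Stokes equations, for every adiabatic exponent $\gamma>1$, all physical viscosities and every mass of the ball. We construct finite energy weak solutions with bounded density in which the ball, driven only by gravity, hits the floor with non-zero speed and rebounds any prescribed number of times, with prescribed restitution coefficients. The ball is either thrown from the floor into a uniform gas, or dropped in a gas whose density is smooth and vanishes only on a segment. As a consequence, finite energy weak solutions with smooth, contact-free initial data need not be unique. The proof adapts the Lagrangian localization of Fan-Li \cite{FL} to a gap which opens and closes.
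\end{abstract}

\section{Introduction and the main results}
Let $\Omega\subset\mathbb R^3$ be a smooth bounded container, invariant under the rotations and reflections which fix the vertical axis. We write $x=(x',x_3)$, $r=|x'|$, $\e=(0,0,1)$, and denote by $B_h$ the open unit ball centred at $(1+h)\e$. We assume that $\Omega$ coincides with $\{x_3>0\}$ near the origin and that $\overline{B_0}\setminus\{0\}\subset\Omega$. A homogeneous ball of mass $M>0$ occupies $B_{h(t)}$, and a gas with density $\rho$ and velocity $u$ fills $\F_{h(t)}\triangleq\Omega\setminus\overline{B_{h(t)}}$. Under a gravity $g>0$ they obey
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\div(\rho u)=0,\\
(\rho u)_t+\div(\rho u\otimes u)-Lu+\na P=-\rho g\e,\\
Mh''=-Mg+\int_{\partial B_h}(\mathbb S(u)-PI)n\cdot\e\,dS.
\end{cases}
\end{equation}
Here $n$ is the outer normal of the ball, $\mathbb S(u)=\mu(\na u+\na u^T)+\lambda\div u\,I$, $Lu=\div\mathbb S(u)$, and
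\begin{equation}\label{phys}
P=\rho^\gamma,\quad\gamma>1,\quad\mu>0,\quad2\mu+3\lambda\ge0.
\end{equation}
The non-slip conditions read
\begin{equation}\label{BC}
u=0\ \text{ on }\partial\Omega,\qquad u=h'\e\ \text{ on }\partial B_h.
\end{equation}
Our solutions have the symmetry of $\Omega$. Hence the horizontal force and the torque vanish, and no constraint acts on the ball.

Whether a solid can reach a wall through a viscous fluid is a basic question of fluid-structure interaction. For incompressible fluids, Starovoitov \cite{St1} showed that smooth bodies can touch only with zero relative speed. Hesla \cite{He}, Hillairet \cite{Hi} and Hillairet-Takahashi \cite{HT} then proved that a disc or a ball does not reach a flat wall at all. Contact becomes possible for rough bodies \cite{GH} and under slip conditions \cite{GHW}. Starovoitov \cite{St2} also gave an example of non-uniqueness, which relies on a singular external force.

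For compressible fluids, Desjardins-Esteban \cite{DE} constructed weak solutions up to the first contact. Feireisl \cite{Fe} obtained global finite energy weak solutions for $\gamma>3/2$, regardless of contacts. Strong solutions and weak-strong uniqueness in the absence of contact are studied in \cite{HM,HMTT,KNP}. The effect of compressibility on the lubrication film has been examined by asymptotic and numerical methods in \cite{KS,BCC}. The closest rigorous work is that of Jin-Ne\v casov\'a-Oschmann-Roy \cite{JNOR}. They prove that a heavy body with lower tip $x_3=h+r^{1+a}$ reaches the floor if
$$\gamma>3,\qquad a<\min\Big\{\frac13,\frac{3(\gamma-3)}{4\gamma+3}\Big\},$$
and they leave open whether collision can occur above this threshold. A ball corresponds to $a=1$; see also the survey \cite{Os}.

Two questions thus remain in the range $\gamma>3/2$ of the existence theory. Can a ball collide with the wall? If it can, do the equations and the energy inequality determine what happens next? We show that the first answer is yes and the second is no.

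We first fix the notion of solution. Let $\varrho$ be the extension of $\rho$ by $M/|B_0|$ inside the ball, extend $u$ by $h'\e$, and set
$$E(t)\triangleq\int_\Omega\Big(\frac12\varrho|u|^2+\varrho gx_3\Big)dx+\int_{\F_{h(t)}}\frac{\rho^\gamma}{\gamma-1}\,dx.$$
Following \cite{Fe,JNOR}, we call $(\rho,u,h)$ a \emph{finite energy weak solution} on $[0,T)$ if the following conditions hold.
\begin{itemize}
\item $h\ge0$ is Lipschitz, $0\le\varrho\in L^\infty(0,T;L^\gamma)\cap C([0,T);L^1)$, and $u\in L^2(0,T;H^1_0(\Omega))$.
\item $(\varrho,u)$ is a distributional and renormalized solution of the continuity equation.
\item For every $\varphi\in C_c^\infty(\Omega\times[0,T))$ with $\na\varphi+\na\varphi^T=0$ near $\{(x,t):x\in\overline{B_{h(t)}}\}$,
\begin{equation}\label{weak}
\iint\big(\varrho u\cdot\varphi_t+(\varrho u\otimes u+\varrho^\gamma I-\mathbb S(u)):\na\varphi-\varrho g\varphi_3\big)dxdt=-\int\varrho_0u_0\cdot\varphi(\cdot,0)\,dx.
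\end{equation}
\item $E(t)+\int_0^t\int\mathbb S(u):\na u\,dxds\le E(0)$ for a.e. $t$.
\end{itemize}

Next, the width of the gap under $B_h$ is $H=h+H_0$, where $H_0(r)=1-\sqrt{1-r^2}$. Fix a small $r_0$ and a smooth radial function $0\le\chi\le1$, equal to $1$ for $|x|\le r_0$ and to $0$ for $|x|\ge2r_0$. We extend the width to the whole fluid domain by
\begin{equation}\label{delta}
\delta_0\triangleq\chi H_0+1-\chi,\qquad\delta\triangleq h+\delta_0.
\end{equation}
For small $h$, the function $\delta_0$ vanishes in $\overline{\F_h}$ only on the segment $\{r=0,\ 0\le x_3\le h\}$. Given $\bar\rho>0$ and $h_0,V_0\ge0$, our initial data are
\begin{equation}\label{data}
h(0)=h_0,\quad h'(0)=V_0,\qquad\rho_0=\bar\rho\,\frac{\delta_0}{h_0+\delta_0},\quad u_0=0\ \text{ in }\F_{h_0}.
\end{equation}
If $h_0=0$, the gas is \textbf{uniform and at rest}, and the ball is thrown upwards from the floor. If $V_0=0$, the data are \textbf{smooth}, and the ball is dropped from a positive height. We put
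$$V\triangleq(V_0^2+2gh_0)^{1/2}.$$

\begin{theorem}\label{T1}
Assume \eqref{phys}, and let $N\in\mathbb N$ and $\theta_*\in(0,1]$. There is $\varepsilon>0$, depending only on $\Omega,\mu,\lambda,\gamma,\bar\rho,g,M,N,\theta_*$, with the following property. If $0<V\le\varepsilon$ and $\theta_1,\dots,\theta_N\in[\theta_*,1]$, then there are times $0=t_0<t_1<\dots<t_{N+1}$ and a finite energy weak solution of \eqref{NS}--\eqref{BC}, \eqref{data} on $[0,t_{N+1})$ such that:

1). For $0\le k\le N$, $h$ is $C^1$ on $[t_k,t_{k+1}]$ and positive on $(t_k,t_{k+1})$, where
$$|h'(t)-h'(t_k+)+g(t-t_k)|\le V^{1+1/400}.$$

2). The ball hits the floor with non-zero speed at $t_1,\dots,t_{N+1}$, and rebounds at $t_1,\dots,t_N$:
$$h(t_k)=0,\qquad h'(t_k-)=-\theta_1\cdots\theta_{k-1}V\big(1+O(V^{1/400})\big),\qquad h'(t_k+)=-\theta_kh'(t_k-).$$

3). The density of the gas satisfies
\begin{equation}\label{rhobound}
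\frac{\bar\rho}2\,\frac{\delta_0}{h(t)+\delta_0}\le\rho\le2\bar\rho\,\frac{\delta_0}{h(t)+\delta_0}.
\end{equation}
\end{theorem}

The freedom in the choice of $\theta_1$ answers the second question.

\begin{theorem}\label{T2}
Assume \eqref{phys}, let $V_0=0$, and let $h_0>0$ be small. There are times $0<t_1<T$ and a family of finite energy weak solutions on $[0,T)$, indexed by $\theta\in[1/2,1]$, with the same smooth data \eqref{data} and with $\rho\le2\bar\rho$. They coincide up to the collision time $t_1$, and they are pairwise different afterwards.
\end{theorem}

\begin{remark}
In contrast with \cite{JNOR}, the body is a ball, its mass is arbitrary, every $\gamma>1$ is allowed, and the impact speed is identified. On the other hand, we construct particular solutions, whereas \cite{JNOR} treats all weak solutions with vertical motion. For $\gamma>3/2$ our solutions extend to all times, by applying the existence theorem of \cite{Fe} from an instant of the last flight.
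\end{remark}

\begin{remark}
We do not treat data which have both $h_0>0$ and $\inf\rho_0>0$, and we use the symmetry and the smallness of $V$. In our solutions the density vanishes during each flight on the segment below the ball. When $h_0=0$, this vacuum is created by the take-off.

For $\gamma\ge2$ some depletion is unavoidable in any collision. At contact, the part $\{r<R\}$ of the gap has volume $O(R^4)$. By H\"older's inequality and the finiteness of $E$, it contains a mass $o(R^{4-4/\gamma})=o(R^2)$. So the mass of gas per unit area of the floor must vanish at the contact point.
\end{remark}

Our method comes from the work of Fan-Li \cite{FL} on fixed domains with non-slip walls. They separate the vacuum from the region of positive density by surfaces moving with the fluid, and they localize energy estimates by functions frozen in Lagrangian coordinates. They control the pressure-driven part of the velocity by local elliptic estimates and by H\"older estimates along pairs of flow lines. The last device goes back to Perepelitsa \cite{Pe}, and the underlying splitting of the velocity appears also in Sun-Wang-Zhang \cite{SWZ}. Three points need attention here.

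\textit{1. The partition by material tubes.}

In \cite{FL} the vacuum stays away from the wall, while here it joins the two walls. We therefore use tubes around the vacuum segment in place of layers along the boundary. The flow preserves the radii of these tubes up to a factor close to one. So each column of gas keeps its mass, and at every impact it returns to a density close to $\bar\rho$. This is why $\gamma$ plays no role.

\textit{2. Flow lines through a collision.}

Since $\|\na u\|_{L^\infty}\gtrsim|h'|/h$ is not integrable in time, the flow is not Lipschitz. We measure the separation of two particles in a metric which includes their relative heights in the gap. In this metric the backward flow is H\"older continuous, even across a contact (Lemma \ref{Lflow}). This suffices to propagate some H\"older regularity of the density.

\textit{3. The response to an impact.}

An impact produces a velocity jump at the surface of the ball. For such data the global estimates of Hoff type \cite{Ho} give only the non-integrable rate $t^{-5/4}$ for the Lipschitz norm. We cut the data into a thin tube, which has little mass, and small cubes, which we separate by transported exponential weights. This makes the rate integrable (Lemma \ref{Lloc}).

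Section \ref{S2} contains elliptic estimates which are uniform in $h$, and the approximate problem. Section \ref{S3} deals with the density and Section \ref{S4} with the velocity. The theorems are proved in Section \ref{S5}, and the local theory is given in the Appendix.

\section{Preliminaries}\label{S2}
We write $A\les B$ for $A\le CB$. Here $C$ may depend on the parameters on which $\varepsilon$ depends, but never on $V$, on $h$, or on the parameter $\eta$ introduced below. The symbols $\|\cdot\|_p$ and $[\,\cdot\,]_\beta$ denote the $L^p$ norm and the H\"older seminorm on $\F_h$, and $\dot z=z_t+u\cdot\na z$. We fix
$$\nu=\frac1{100},\qquad\alpha=\frac1{200},\qquad\kappa=\frac1{1000}.$$

\subsection{The geometry of the gap}
Throughout, $h>0$ is small, and \emph{the gap} means $\F_h\cap\{|x|<r_0\}$. In the gap $\delta=H$, and in the rest of $\F_h$ we have $\delta_0\gtrsim1$. Moreover $|\na\delta|\les\delta_0^{1/2}$ and $|\na^2\delta|\les1$.

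Any $x,y\in\F_h$ are joined in $\F_h$ by a path of length $\les|x-y|$. In the gap one moves first along a level set of $x_3/H$ and then vertically. Hence gradient bounds imply Lipschitz bounds, uniformly in $h$. A function $z$ vanishing on $\partial\F_h$ satisfies
\begin{equation}\label{poinc}
|z|\les\delta\|\na z\|_\infty,\qquad\|z/\delta\|_2\les\|\na z\|_2.
\end{equation}

Choose a smooth symmetric function $\chi_1$ which equals $1$ on $\partial B_h\setminus\{|x|<r_0\}$ for all small $h$, and $0$ on $\partial\Omega\setminus\{|x|<r_0\}$. Set
$$f\triangleq\chi\frac{x_3}{H}+(1-\chi)\chi_1,\qquad U\triangleq h'f\e,\qquad\Lambda\triangleq L(f\e).$$
Then $U$ satisfies \eqref{BC}. In the gap $\Lambda=\mu x_3\Delta(H^{-1})\e+(\mu+\lambda)\na(H^{-1})$. Therefore
\begin{equation}\label{fest}
|\na^jf|\les\delta^{-j}\ \ (j\le2),\qquad|\Lambda|\les\delta^{-3/2},\qquad|\na\Lambda|+|\partial_h\Lambda|\les\delta^{-5/2}.
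\end{equation}
A direct computation gives
\begin{equation}\label{cancel}
(\partial_t+U\cdot\na)f=0,\qquad\delta^{-1}(\partial_t+U\cdot\na)\delta-\div U=0\qquad\text{in the gap}.
\end{equation}
Consequently both left-hand sides are $O(|h'|)$ in $C^1(\overline{\F_h})$.

\subsection{Elliptic estimates}
Fix a small $c_0$ and let $D_x=\F_h\cap\{y:|y-x|<c_0\delta(x)\}$. On the ball of twice this radius, $\delta$ is comparable to $\delta(x)$. After dilation by $1/\delta(x)$, the part of $\partial\F_h$ in that ball is empty or a graph with uniform smooth bounds. Hence the interior and boundary $L^p$ and Schauder estimates for $L$ (see \cite{ADN}) hold on $D_x$ in scale invariant form, uniformly in $x$ and $h$. We put
$$\langle G\rangle(x)\triangleq\Big(\delta(x)^{-3}\int_{D_x}|G|^4dy\Big)^{1/4}.$$
For related estimates in narrow regions we refer to \cite{LLBY}.

\begin{lemma}\label{Lell}
Let $z\in H^1_0(\F_h)$.

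1). Suppose that $Lz=\div G+\Phi$ and $\langle G\rangle+\delta\langle\Phi\rangle\le\delta^{-a}$, with $|a|\le1$. Then
\begin{equation}\label{ell1}
\langle\na z\rangle+|z|/\delta\les\delta^{-a}.
\end{equation}

2). Suppose that $Lz\in L^6$. Then
\begin{equation}\label{ell2}
\|\na z/\delta\|_2\les\|Lz\|_2,\qquad\|\na z\|_{C^{1/2}}\les\|Lz\|_6,\qquad\|\na z\|_\infty\les\|Lz\|_2^{1/2}\|Lz\|_6^{1/2},
\end{equation}
and for every $x\in\F_h$ and $d>0$,
\begin{equation}\label{ell3}
|\na z(x)|\les d^{-3/2}\|\na z\|_{L^2(\F_h\cap\{|y-x|<d\})}+d^{1/2}\|Lz\|_6.
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi>0$ be Lipschitz, with $\delta|\na\psi|/\psi$ uniformly small. Testing the equation with $\psi^2z$ and applying \eqref{poinc} to $\psi z$, we obtain
\begin{equation}\label{wen}
\|\psi\na z\|_2+\|\psi z/\delta\|_2\les\|\psi G\|_2+\|\psi\delta\Phi\|_2.
\end{equation}

1). Fix $y\in\F_h$. For a small constant $c_1$, define
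$$\tilde\delta=\min\{\delta,c_1\},\qquad\omega(x)=\min\{c_1,\ \delta(x)+\delta(y)+\sqrt{c_1}\,|x'-y'|\},\qquad\psi=\tilde\delta^a\omega^{-2}.$$
Both $\tilde\delta$ and $\omega$ are constant where $\delta\ge c_1$. Elsewhere they are at least $\delta$, and their gradients are $O(\sqrt{c_1})$. So \eqref{wen} applies once $c_1$ is fixed small enough. Covering $\F_h$ by sets $D_x$, we bound the square of its right-hand side by
$$C\int_{\F_h}\omega^{-4}dx\les1+\int_{\mathbb R^2}(\delta(y)+|x'-y'|)^{-3}dx'\les\delta(y)^{-1}.$$
On the double of $D_y$, the weight $\psi$ is comparable to $\delta(y)^{a-2}$. Thus the mean of $|\na z|^2+|z/\delta|^2$ over that set is $\les\delta(y)^{-2a}$. The local $W^{1,4}$ estimate and the embedding $W^{1,4}\subset L^\infty$ give \eqref{ell1} at $y$.

2). The choice $\psi=1/\tilde\delta$ gives $\|\na z/\delta\|_2+\|z/\delta^2\|_2\les\|Lz\|_2$. The local $H^2$ estimate then yields $\|\na z\|_{L^6(D_x)}\les\|Lz\|_2$.

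Since $\delta\langle Lz\rangle\les\delta^{1/2}\|Lz\|_6$, part 1) with $a=-1/2$ and the local $W^{2,6}$ estimate give
\begin{equation}\label{ell4}
\delta(x)^{-1/2}|\na z(x)|+[\na z]_{C^{1/2}(D_x)}\les\|Lz\|_6.
\end{equation}
If $y\notin D_x$, then $\delta(x)+\delta(y)\les|x-y|$. So \eqref{ell4} implies the global $C^{1/2}$ bound.

Finally, for $p=2$ and $p=6$,
$$|\na z(x)|\les d^{-3/p}\|\na z\|_{L^p(D_x\cap\{|y-x|<d\})}+d^{1/2}\|Lz\|_6.$$
This follows by averaging if $d\le c_0\delta(x)$, and from \eqref{ell4} otherwise. The case $p=2$ is \eqref{ell3}. The case $p=6$, $d=\|Lz\|_2/\|Lz\|_6$ completes \eqref{ell2}.
\end{proof}

\subsection{The approximate problem}\label{SS23}
We need a local theory of the type developed in \cite{HM,HMTT}. A proof is given in the Appendix.

\begin{lemma}\label{Llocal}
Let $h(0)>0$ be small. Let $\rho_0\in W^{1,6}$ and $u_0\in W^{5/3,6}$ be symmetric, with $\inf\rho_0>0$, and let $u_0$ satisfy \eqref{BC}. Then \eqref{NS}--\eqref{BC} has a unique symmetric local solution with
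$$0<\rho\in C_tW^{1,6},\qquad u\in L^6_tW^{2,6}\cap W^{1,6}_tL^6\subset C_tW^{5/3,6}\subset C_tC^1,\qquad h\in W^{2,6}.$$
It continues as long as the ball stays away from $\partial\Omega$ and $\int\|\na u\|_\infty^2dt$ stays finite.
\end{lemma}

Let $0<\eta\le V^3$ and $\delta_\eta\triangleq\eta+\delta_0$. We let the ball rebound at height $\eta$ instead of $0$. For a given height, let $f_\eta$ be a smooth symmetric function such that
$$0\le f_\eta\le1,\qquad f_\eta=1\text{ on the ball},\qquad f_\eta=0\text{ on }\partial\Omega,\qquad\|f_\eta\|_2\le\eta.$$
We apply Lemma \ref{Llocal} at $t_0=0$ with
\begin{equation}\label{adata}
h=h_0+\eta,\qquad h'=V_0,\qquad\rho=\bar\rho\,\delta_\eta/\delta,\qquad u=V_0f_\eta\e.
\end{equation}
Let $t_k$ be the first time after $t_{k-1}$ at which $h=\eta$. For $k\le N$ we restart at $t_k$ with the same $\rho$ and $h$, and with
\begin{equation}\label{jump}
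h'(t_k+)=-\theta_kh'(t_k-),\qquad u(t_k+)=u(t_k-)+\big(h'(t_k+)-h'(t_k-)\big)f_\eta\e.
\end{equation}
We call $(t_k,t_{k+1})$ the $k$-th \emph{flight}, and we write $\hat t=t-t_k$ on it. The symbol $h''$ always denotes the derivative inside the flights. Note that $h\ge\eta$, so that $\delta\ge\delta_\eta$. The flow lines $X(s;x,t)$ are defined by $\partial_sX=u(X,s)$ and $X(t;x,t)=x$. They continue across the times $t_k$.

We decompose
\begin{equation}\label{split}
u=U+v+w,\qquad Lv=\na P-h'\Lambda,\qquad v|_{\partial\F_h}=0.
\end{equation}
Then $w$ vanishes on $\partial\F_h$, and on each flight
\begin{equation}\label{weq}
\rho\dot w-Lw=\rho\mathcal R,\qquad\mathcal R\triangleq-g\e-\dot U-\dot v.
\end{equation}
Finally we set
$$\tilde u\triangleq u-U,\qquad K(t)\triangleq V+\|\na\tilde u\|_\infty,\qquad Y(t)\triangleq\|\na w\|_{C^\alpha}.$$

\section{A priori estimates I: The density}\label{S3}
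Suppose that the approximate solution exists on $[0,T]$ and that this interval meets at most $N+1$ flights. The last flight is understood to be cut at $T$. The construction rests on the next lemma, which is proved in Subsection \ref{SS43}.

\begin{lemma}\label{Lboot}
There is $\varepsilon>0$, independent of $\eta$ and $T$, such that if $V\le\varepsilon$ and
\begin{equation}\label{boot}
\int_0^T|h''+g|\,dt\le V^{1+\nu/4},\qquad\int_0^TKh^{-2\kappa}dt\le V^{3/4},\qquad\int_0^T\hat t^{\,1-\nu}Y^2dt\le V^2,
\end{equation}
then these inequalities hold with their right-hand sides halved.
\end{lemma}

In Sections \ref{S3} and \ref{S4} we assume \eqref{boot} and take $V$ small. We begin with the trajectory of the ball.

\begin{lemma}\label{Ltraj}
We have $T\les V$, $|h'|\les V$ and $h\les V^2$. On the $k$-th flight,
\begin{equation}\label{ballistic}
h'^2+2g(h-\eta)=(\theta_1\cdots\theta_k)^2V^2+O(V^{2+\nu/4}).
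\end{equation}
For some $c>0$, the part of a flight where $h\le cV^2$ consists of at most two intervals: an initial one on which $h'\ge cV$, and a final one on which $h'\le-cV$. Moreover, for each fixed $a\in[0,1)$, for $s<t$ in the same flight, and for every interval $I\subset[0,T]$,
\begin{gather}
\int_0^Th^{-a}dt\les V^{1-2a},\qquad\int_s^t\frac{|h'|}h\,dt'\les|\log h(s)|+|\log h(t)|,\label{hint}\\
\int_IY\,dt\les V|I|^{\nu/2},\qquad\int_0^TYh^{-2\kappa}dt\les V.\label{Yint}
\end{gather}
\end{lemma}
\begin{proof}
On the $k$-th flight $|h'-h'(t_k+)+g\hat t\,|\le V^{1+\nu/4}$. Since $h\ge\eta$, the first three bounds follow by induction on $k$. The identity $(h'^2+2gh)'=2h'(h''+g)$ and \eqref{jump} then give \eqref{ballistic}.

By \eqref{ballistic}, $|h'|\ge cV$ wherever $h\le cV^2$. A component of this set on which $h$ increases must reach back to the beginning of the flight. A component on which $h$ decreases must reach its end. Using $h$ as the variable of integration on these two intervals, we get \eqref{hint}.

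The first bound in \eqref{Yint} follows from \eqref{boot} and the Cauchy-Schwarz inequality. For the second we need $\int\hat t^{\,\nu-1}h^{-4\kappa}dt\les1$. This follows from H\"older's inequality with exponents $2/(2-\nu)$ and $2/\nu$, because $8\kappa/\nu<1$.
\end{proof}

\subsection{Material tubes and pointwise bounds}
The quantity $\rho\delta$ measures the mass of a column of gas. It satisfies
\begin{equation}\label{column}
(\rho\delta)^{\textstyle\cdot}=\rho\delta\,\Xi,\qquad\Xi\triangleq-\div u+\dot\delta/\delta=-\div\tilde u+\tilde u\cdot\na\delta/\delta+\Xi_0,
\end{equation}
where $\Xi_0=O(V)$ in $C^1$ by \eqref{cancel}. In view of \eqref{poinc}, for $0<\beta\le\alpha$,
\begin{equation}\label{Xi}
\|\Xi\|_\infty\les K,\qquad[\Xi]_\beta\les[\na v]_\beta+Y+Kh^{-\beta}.
\end{equation}

\begin{lemma}\label{Lrho}
Along each flow line, $\log\delta_\eta$ varies by $O(V^{3/4})$ on $[0,T]$. Moreover,
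\begin{equation}\label{rho}
\rho=\bar\rho\,\frac{\delta_\eta}\delta\big(1+O(V^{3/4})\big),
\end{equation}
and, with $m\triangleq V\delta^{-1/2}+V^{3/4}$,
\begin{equation}\label{v0}
|P-\bar\rho^\gamma|+\langle\na v\rangle+|v|/\delta\les m.
\end{equation}
\end{lemma}
\begin{proof}
The horizontal part of $u$ equals that of $\tilde u$, and it vanishes on the axis by symmetry. So it is $O(Kr)$ in the gap, where $|\na\delta_\eta|\les r$ and $\partial_3\delta_\eta=0$. Outside the gap $|u|\les K$ and $\delta_\eta\gtrsim1$. In both cases $|\dot\delta_\eta|\les K\delta_\eta$. Since $\int K\,dt\le V^{3/4}$, the first claim follows. Together with \eqref{adata}, \eqref{column} and \eqref{Xi}, it gives \eqref{rho}.

Next, $0\le1-\delta_\eta/\delta\le(h/\delta)^{1/2}\les V\delta^{-1/2}$. Hence $P-\bar\rho^\gamma$ is the sum of two functions bounded by $CV\delta^{-1/2}$ and $CV^{3/4}$ respectively. Also $\delta|h'\Lambda|\les V\delta^{-1/2}$. By linearity, \eqref{ell1} with $a=1/2$ and $a=0$ yields \eqref{v0}.
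\end{proof}

Since $h\les V^2$, we have the elementary bounds
\begin{equation}\label{m}
1+m+V^{3/4}h^{-\kappa}\les Vh^{-1/2},\qquad\delta m+\delta m^2\les V^{3/4}.
\end{equation}

\subsection{H\"older estimates along the flow}
For two flow lines $X_1,X_2$ and a function $\phi$, we write $\{\phi\}(t)=\phi(X_1(t),t)-\phi(X_2(t),t)$. We measure their separation by
$$q(t)\triangleq|\{x\}|+|\{f\}|.$$
This function is continuous across the times $t_k$, and $q\les\min\{1,|\{x\}|/h\}$.

\begin{lemma}\label{Lflow}
If $s\le t$ lie in the closure of one flight, then $q(s)\les q(t)^{\beta_*}$ with $\beta_*=(\kappa/3)^2$.
\end{lemma}
\begin{proof}
Let $\xi=x-hf\e$, so that $\dot\xi=\tilde u-h\dot f\e$. By \eqref{poinc}--\eqref{cancel},
$$|\dot f|\les K,\qquad|\na\dot f|\les K/h,\qquad|\na\dot\xi|\les K.$$
For $0<\epsilon\le1$ put $Q=|\{\xi\}|/(h+\epsilon)+|\{f\}|$. Then $|\{x\}|\le(h+\epsilon)Q$ and $q\les Q\les q/\epsilon$. We estimate $\{\dot f\}$ by the gradient bound when $h>\epsilon$, and by the supremum bound when $h\le\epsilon$. This gives
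$$-Q'\le\Big(\frac{(h')_+}{h+\epsilon}+CK\Big)Q+CK\mathbf 1_{\{h\le\epsilon\}}.$$
Let $\mathcal E(s,t)=\exp\int_s^t(h')_+/(h+\epsilon)\,dt'$. Gr\"onwall's inequality, applied backwards in time, yields
$$Q(s)\les\mathcal E(s,t)Q(t)+\int_s^t\mathcal E(s,t')K(t')\mathbf 1_{\{h(t')\le\epsilon\}}dt'.$$

Suppose first that $s,t$ lie in the initial interval of Lemma \ref{Ltraj}. Then $\mathcal E(s,t')=(h(t')+\epsilon)/(h(s)+\epsilon)$. This is always $\les1/\epsilon$, and it is at most $2$ when $h(t')\le\epsilon$. If instead $s,t$ both lie in the rest of the flight, then $\mathcal E\les1$. In either case \eqref{boot} gives
$$q(s)\les\epsilon^{-2}q(t)+\epsilon^\kappa.$$
The choice $\epsilon=\min\{1,q(t)^{1/3}\}$ shows that $q(s)\les q(t)^{\kappa/3}$. The general case follows by composing these two.
\end{proof}

\begin{lemma}\label{Lholder}
There is $\beta>0$, depending only on $N$ and $\Omega$, such that
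\begin{equation}\label{v1}
[\rho]_\beta\les h^{-\kappa},\qquad|\na v|\les mh^{-\kappa}.
\end{equation}
\end{lemma}
\begin{proof}
\textit{Step 1. Schauder estimates.} For each fixed $\beta\in(0,\alpha]$, the local Schauder estimate and \eqref{v0} give
\begin{equation}\label{sch}
|\na v(x)|+\delta(x)^\beta[\na v]_{C^\beta(D_x)}\les m(x)+\delta(x)^\beta[P]_{C^\beta(D'_x)},
\end{equation}
where $D'_x$ is the double of $D_x$. For $y\notin D_x$ we have $\delta(x)+\delta(y)\les|x-y|$. So \eqref{m} and \eqref{sch} imply
\begin{equation}\label{sch2}
[\na v]_\beta\les[\rho]_\beta+Vh^{-1/2-\beta}.
\end{equation}

\textit{Step 2. Induction over the flights.} Assume that for some $\beta_k\in(0,1]$ and all pairs of flow lines,
\begin{equation}\label{ind}
|\{\rho\delta\}(t_k)|\les q(t_k)^{\beta_k}.
\end{equation}
By \eqref{adata} this holds for $k=0$ with $\beta_0=1$. On the $k$-th flight, \eqref{column} gives $\rho=\rho^\sharp e^\zeta$, where
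$$\rho^\sharp(x,t)=\frac{(\rho\delta)(X(t_k;x,t),t_k)}{\delta(x,t)},\qquad\zeta(x,t)=\int_{t_k}^t\Xi(X(s;x,t),s)\,ds.$$
The function $\zeta$ is bounded, hence so is $\rho^\sharp$ by \eqref{rho}. From \eqref{ind} and Lemma \ref{Lflow},
$$|\rho^\sharp(x,t)-\rho^\sharp(y,t)|\les\min\{1,\ h^{-3}|x-y|^{\beta_k\beta_*}\}\le h^{-\kappa}|x-y|^{\kappa\beta_k\beta_*/3}.$$
Next, $\|\na u\|_\infty\les|h'|/h+K$. By \eqref{hint} there is $C_1\ge1$ such that, within a flight,
$$|X(s;x,t)-X(s;y,t)|\les\big(h(s)h(t)\big)^{-C_1}|x-y|.$$
Here $C_1$ can be taken to depend only on $\Omega$, since the integral of $|h'|/h$ over $\{h\ge cV^2\}$ is bounded.

Fix $\beta\le\min\{\kappa\beta_k\beta_*/3,\ \kappa/C_1\}$ and set $Z(t)=h(t)^\kappa[\zeta(t)]_\beta$. For fixed $\eta$ this function is bounded, by Lemma \ref{Llocal}. We have $[\rho]_\beta\les h^{-\kappa}(1+Z)$. Therefore \eqref{Xi} and \eqref{sch2} give
$$Z(t)\les\int_{t_k}^th^{-\kappa}[\Xi]_\beta\,ds\les\int_{t_k}^th^{-2\kappa}\big(1+Z+Vh^{-1/2}+Y+K\big)ds.$$
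By \eqref{boot}, \eqref{hint}, \eqref{Yint} and Gr\"onwall's inequality, $Z\les1$ and $\int[\Xi]_\beta\,ds\les1$. This proves the first bound in \eqref{v1} on the $k$-th flight.

If this flight is completed, then \eqref{column} and Lemma \ref{Lflow} yield
$$|\{\rho\delta\}(t_{k+1})|\les q(t_k)^{\beta_k}+\int_{t_k}^{t_{k+1}}[\Xi]_\beta\,q(s)^\beta ds\les q(t_{k+1})^{\beta\beta_*}.$$
This is \eqref{ind} for $k+1$. After at most $N+1$ steps we keep the smallest $\beta$.

\textit{Step 3. The Lipschitz bound.} By \eqref{v0} and interpolation, $[P]_{C^{\kappa\beta}(D'_x)}\les m^{1-\kappa}h^{-\kappa^2}$. Since $m\gtrsim h^{1/2}$, this is $\les mh^{-\kappa}$. We conclude by \eqref{sch} with the exponent $\kappa\beta$.
\end{proof}

\section{A priori estimates II: The velocity}\label{S4}
\subsection{The force on the ball and the source term}
We use the coercive form
$$\mathfrak a(z,\varphi)=\int_{\F_{h(t)}}\big(\mu\na z:\na\varphi+(\mu+\lambda)\div z\div\varphi\big)dx.$$
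In Lagrangian coordinates, the measure $\rho\,dx$ and the space $H^1_0$ do not depend on time. For fixed $\eta$ the form $\mathfrak a$ is Lipschitz in time, also across the times $t_k$. Its derivative satisfies
\begin{equation}\label{aprime}
|\mathfrak a'(z,\varphi)|\les\int|\na u||\na z||\na\varphi|\,dx.
\end{equation}

\begin{lemma}\label{Lforce}
We have
\begin{equation}\label{force}
|h''+g|\les V^{3/4}h^{-\kappa}+Y,\qquad\|\mathcal R\|_\infty\les Vh^{-1/2}+Y.
\end{equation}
The functions $j_0\triangleq w(0)$ and $j_k\triangleq w(t_k+)-w(t_k-)$ satisfy $\|j_k\|_\infty\les V$.
\end{lemma}
\begin{proof}
A constant pressure exerts no force, and $\int_{\partial B_h}\delta^{-1}dS\les|\log h|$. So \eqref{v0} and \eqref{v1} give
$$|h''+g|\les\int_{\partial B_h}\big(V/\delta+mh^{-\kappa}+Y\big)dS\les V^{3/4}h^{-\kappa}+Y.$$

The function $v$ is defined by $\mathfrak a(v,\varphi)=\int(P\div\varphi+h'\Lambda\cdot\varphi)dx$. We differentiate this identity in time, for test functions with $\dot\varphi=0$. Using $\dot P=-\gamma P\div u$, \eqref{fest} and \eqref{aprime}, we find that $\dot v\in H^1_0$ solves $L\dot v=\div G+\Phi$ with
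$$|G|\les|\na u|(1+|\na v|),\qquad|\Phi|\les|h''|\delta^{-3/2}+V\delta^{-5/2}\big(V+|u|+\delta|\na u|\big).$$
Here $|u|+\delta|\na u|\les V+\delta mh^{-\kappa}+\delta Y$. Thus, by \eqref{v0} and \eqref{m},
$$\delta\langle G\rangle+\delta^2\langle\Phi\rangle\les|h''|+(1+m)\big(V+\delta mh^{-\kappa}+\delta Y\big)\les Vh^{-1/2}+Y.$$
Now \eqref{ell1} with $a=1$ gives $\|\dot v\|_\infty\les Vh^{-1/2}+Y$. The same bound holds for $\dot U=(h''f+h'\dot f)\e$, because $|\dot f|\les V+|\tilde u|/\delta\les m+Y$. This proves \eqref{force}.

At $t_k$ the jumps of $u$ and $U$ are $O(V)$. The jump of $v$ solves the Lam\'e system with a right-hand side $O(V\delta^{-3/2})$, so it is $O(V)$ by \eqref{ell1}. At $t=0$ the error term in \eqref{rho} is absent, and the proof of \eqref{v0} gives $|v|\les V$.
\end{proof}

\subsection{Local energy estimates for the linear problem}
Let $z(t)=\mathcal S(t,s)z_0$ be the solution of
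$$\rho\dot z=Lz\ \text{ in }\F_{h(t)},\qquad z|_{\partial\F_{h(t)}}=0,\qquad z(s)=z_0\in L^2.$$
In Lagrangian coordinates this is a variational parabolic problem whose form is symmetric and Lipschitz in time. So it has a unique solution. Difference quotients in time show that $\dot z\in L^\infty_tL^2\cap L^2_tH^1_0$ away from $t=s$, and that
\begin{equation}\label{ids}
\begin{gathered}
\tfrac12\tfrac d{dt}\|\sqrt\rho z\|_2^2+\mathfrak a(z,z)=0,\qquad\|\sqrt\rho\dot z\|_2^2+\tfrac12\tfrac d{dt}\mathfrak a(z,z)=\tfrac12\mathfrak a'(z,z),\\
\tfrac12\tfrac d{dt}\|\sqrt\rho\dot z\|_2^2+\mathfrak a(\dot z,\dot z)=-\mathfrak a'(z,\dot z).
\end{gathered}
\end{equation}
In this subsection we fix $k$, a time $s'\ge\max\{s,t_k\}$ and $\sigma>0$. We let $J$ be the intersection of $[s'+\sigma,s'+2\sigma]$ with the $k$-th flight, and we put $\tau=s'+\sigma-s$. We may assume that $J$ is not empty, so that $\sigma\le\tau\les V$. Impacts between $s$ and $s'$ are allowed.

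The first lemma is a version of Hoff's estimates \cite{Ho} which is uniform in $h$.

\begin{lemma}\label{Lglob}
We have
\begin{equation}\label{glob}
\|Lz\|_{L^2(J;L^6)}+\|\na z\|_{L^4(J;L^\infty)}\les(\sigma\tau)^{-1/2}\|\sqrt{\rho(s)}\,z_0\|_2.
\end{equation}
\end{lemma}
\begin{proof}
Normalize $\|\sqrt{\rho(s)}z_0\|_2=1$. By \eqref{v1}, $|\na u|\les h^{-\kappa}/\delta+Y$. Hence \eqref{ell2} gives
$$\big\||\na u|\,\na z\big\|_2\les h^{-\kappa}\|\sqrt\rho\dot z\|_2+Y\|\na z\|_2.$$
Combining this with \eqref{aprime} and \eqref{ids}, we get
\begin{align}
\tfrac d{dt}\mathfrak a(z,z)+\|\sqrt\rho\dot z\|_2^2&\les(h^{-2\kappa}+Y)\,\mathfrak a(z,z),\label{H1}\\
\tfrac d{dt}\|\sqrt\rho\dot z\|_2^2+\mathfrak a(\dot z,\dot z)&\les h^{-2\kappa}\|\sqrt\rho\dot z\|_2^2+Y^2\|\na z\|_2^2.\label{H2}
\end{align}
We know that $\int\mathfrak a(z,z)dt\le1$ and $\int(h^{-2\kappa}+Y)dt\les1$. Multiply \eqref{H1} by $t-s$ and apply Gr\"onwall's inequality. Since $s'+\sigma/2-s\ge\tau/2$, we obtain
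$$\sup_{t\ge s'+\sigma/2}\|\na z\|_2^2+\int_{s'+\sigma/2}^T\|\sqrt\rho\dot z\|_2^2dt\les\tau^{-1}.$$
Now multiply \eqref{H2} by $t-s'-\sigma/2\le\hat t$ and integrate within the $k$-th flight. As $\int\hat t\,Y^2dt\le1$, we find
$$\sup_J\|\sqrt\rho\dot z\|_2^2+\int_J\|\na\dot z\|_2^2dt\les(\sigma\tau)^{-1}.$$
Finally $\|Lz\|_2\les\|\sqrt\rho\dot z\|_2$ and $\|Lz\|_6\les\|\na\dot z\|_2$. So \eqref{ell2} gives \eqref{glob}.
\end{proof}

For bounded data we gain a power of $\tau$ by localization. The exponential weights below are those of the Davies-Gaffney method \cite{Da}. As in \cite{FL}, we freeze them in Lagrangian coordinates and let them vary only where the density has a lower bound.

\begin{lemma}\label{Lloc}
We have
\begin{equation}\label{loc}
\|\na z\|_{L^2(J;C^\alpha)}\les\sigma^{\nu-1/2}\|z_0\|_\infty.
\end{equation}
\end{lemma}
\begin{proof}
Let $\|z_0\|_\infty=1$. We introduce three lengths $R\ll l\ll b\ll1$:
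$$b=\tau^{2/15},\qquad l=\tau^{16/45},\qquad R=\tau^{11/30}=\sqrt\tau/b.$$

\textit{Step 1. The partition.} Let $\mathcal T=\F_{h(s)}\cap\{\delta_\eta\le b^2\}$. This set lies in the part $\{r\les b\}$ of the gap. So \eqref{rho} gives $\int_{\mathcal T}\rho\,dx\les b^4$.

Let $Q_i$ be the cubes of a grid of side $l$ which meet $\F_{h(s)}\setminus\mathcal T$. There are $O(l^{-3})$ of them. Write $z=z_{\mathcal T}+\sum_iz_i$, where $z_{\mathcal T}$ and $z_i$ are the solutions with data $z_0\mathbf 1_{\mathcal T}$ and $z_0\mathbf 1_{Q_i\setminus\mathcal T}$. By \eqref{glob} and H\"older's inequality in time,
\begin{equation}\label{near}
\Big\|\,\|\na z_{\mathcal T}\|_\infty+\sup_i\|\na z_i\|_\infty\Big\|_{L^2(J)}\les\frac{\sigma^{1/4}}{(\sigma\tau)^{1/2}}\Big(b^2+\big(l^{-3}l^6\big)^{1/4}\Big)\les\sigma^{-1/4}\tau^{-7/30}.
\end{equation}

\textit{Step 2. The tails.} Let $Q_i^*(t)$ be the image of $3Q_i\cap\F_{h(s)}$ under the flow, for $s\le t\le\min\{s+2\tau,T\}$. The function $\delta_\eta^{1/2}$ is Lipschitz and $l\ll b$, so $\delta_\eta\gtrsim b^2$ on $Q_i^*(s)$. By Lemma \ref{Lrho} the same holds on $Q^*_i(t)$. Therefore, on $Q_i^*(t)$,
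$$\rho\gtrsim b^2,\qquad|\na u|\les Vb^{-2}+K.$$
The time integral of the last bound is $\les1$.

Define $\phi$ by
$$\dot\phi=0,\qquad\phi(x,s)=R^{-1}\min\{\operatorname{dist}(x,Q_i),l\}.$$
Outside $Q_i^*(t)$ we have $\phi=l/R=\tau^{-1/90}$. Inside, the bound on $\na u$ gives $|\na\phi|\les1/R$. Thus $|\na\phi|^2\les\rho/\tau$ everywhere. Testing the equation for $z_i$ with $e^{2\phi}z_i$, we get
$$\frac d{dt}\int\rho|z_i|^2e^{2\phi}dx+\mu\int|\na z_i|^2e^{2\phi}dx\les\int|\na\phi|^2|z_i|^2e^{2\phi}dx\les\frac1\tau\int\rho|z_i|^2e^{2\phi}dx.$$
Since $\phi(\cdot,s)=0$ on $Q_i$, it follows that $\|e^\phi\na z_i\|_{L^2(J;L^2)}\les1$.

Take $d=\sigma^{1/4}\tau^4\le R$. Within distance $d$ of a point of $\F_{h(t)}\setminus Q_i^*(t)$ we have $\phi\ge\tau^{-1/90}-C$. So \eqref{ell3} and \eqref{glob} yield
\begin{equation}\label{far}
\Big\|\sup_{x\notin Q_i^*(t)}|\na z_i|\Big\|_{L^2(J)}\les d^{-3/2}\exp(-\tau^{-1/90})+d^{1/2}(\sigma\tau)^{-1/2}\les\sigma^{-3/8}\tau^{3/2}.
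\end{equation}

\textit{Step 3. Summation.} The flow is a bijection, so each point belongs to a bounded number of the sets $Q^*_i(t)$. We use \eqref{near} for these indices and \eqref{far} for the others. Since $l^{-3}\tau^{3/2}\le1$ and $\sigma\le\tau$, we arrive at
$$\|\na z\|_{L^2(J;L^\infty)}\les\sigma^{-1/4}\tau^{-7/30}+\sigma^{-3/8}\les\sigma^{-29/60}.$$
On the other hand, \eqref{ell2} and \eqref{glob} give $\|\na z\|_{L^2(J;C^{1/2})}\les\sigma^{-1}$. We interpolate between these two bounds. This proves \eqref{loc}, because $\frac{29}{60}\cdot\frac{99}{100}+\frac1{100}<\frac{49}{100}$.
\end{proof}

\subsection{The proof of Lemma \ref{Lboot}}\label{SS43}
By \eqref{force}, \eqref{hint} and \eqref{Yint},
\begin{equation}\label{imp1}
\int_0^T|h''+g|\,dt\les V^{7/4-2\kappa}+V^{1+\nu/2}.
\end{equation}
By \eqref{m} and \eqref{v1} we have $K\les Vh^{-1/2-\kappa}+Y$. Hence
\begin{equation}\label{imp2}
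\int_0^TKh^{-2\kappa}dt\les V^{1-6\kappa}.
\end{equation}

It remains to estimate $Y$. Duhamel's formula for \eqref{weq} reads
$$w(t)=\sum_{t_i<t}\mathcal S(t,t_i)j_i+\int_0^t\mathcal S(t,s)\mathcal R(s)\,ds.$$
Fix $k$ and $\sigma\les V$. Let $J$ and $J^*$ be the parts of the $k$-th flight where $\sigma\le\hat t\le2\sigma$ and $\sigma/2\le\hat t\le2\sigma$ respectively. Define $p<2$ by $1/p=(1+\nu)/2$. From \eqref{force}, \eqref{boot} and Lemma \ref{Ltraj} we infer
\begin{equation}\label{Rint}
\|\mathcal R\|_{L^1(0,T;L^\infty)}\les V,\qquad\sigma^{1-1/p}\|\mathcal R\|_{L^p(J^*;L^\infty)}\les V+\sigma^{1/2}\|Y\|_{L^2(J^*)}\les V.
\end{equation}
For $t\in J$ we write $w=w_1+w_2$, where $w_2$ is the part of the integral with $s\ge t_k+\sigma/2$.

For $w_1$ we apply Lemma \ref{Lloc} with $s'=t_k+\sigma/2$ and with the two lengths $\sigma/2$ and $\sigma$. The corresponding intervals cover $J$. Minkowski's inequality, Lemma \ref{Lforce} and \eqref{Rint} give
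$$\|\na w_1\|_{L^2(J;C^\alpha)}\les V\sigma^{\nu-1/2}.$$

We split $w_2$ according to $\sigma_j\le t-s\le2\sigma_j$, where $\sigma_j=2^{-j}\sigma$ and $j\ge0$. For fixed $j$, cut $J^*$ into consecutive intervals $I$ of length $\sigma_j$, the last one possibly shorter. Each time $t$ receives contributions from at most three of them. By Lemma \ref{Lloc} with $s'=s$, the $L^2(J;C^\alpha)$ norm of the gradient of the $j$-th piece is at most
$$C\sigma_j^{\nu-1/2}\Big(\sum_I\|\mathcal R\|_{L^1(I;L^\infty)}^2\Big)^{1/2}\les\sigma_j^{\nu+1/2-1/p}\|\mathcal R\|_{L^p(J^*;L^\infty)}.$$
The exponent on the right equals $\nu/2>0$. So we can sum over $j$, and \eqref{Rint} shows that $w_2$ obeys the same bound as $w_1$.

Thus $\|Y\|_{L^2(J)}\les V\sigma^{\nu-1/2}$. Summing over dyadic $\sigma\les V$ and over the flights, we obtain
\begin{equation}\label{imp3}
\int_0^T\hat t^{\,1-\nu}Y^2dt\les V^2\sum_\sigma\sigma^\nu\les V^{2+\nu}.
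\end{equation}
Each power of $V$ in \eqref{imp1}, \eqref{imp2} and \eqref{imp3} exceeds the corresponding power in \eqref{boot}. This proves Lemma \ref{Lboot}. \qed

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{S5}
\begin{proof}[Proof of Theorem \ref{T1}]
\textit{Step 1. The approximate solution completes $N+1$ flights.} Fix $\eta$. The three integrals in \eqref{boot} are continuous in $T$ and vanish at $T=0$. By Lemma \ref{Lboot}, \eqref{boot} holds as long as the solution exists.

Consequently $\eta\le h\les V^2$ and $\|\na u\|_\infty\le C(\eta)+Y$. The function $Y$ is square integrable away from the beginning of a flight. By Lemma \ref{Llocal}, the solution cannot break down during a flight or at its end. By Lemma \ref{Ltraj}, each flight ends after a time comparable to $V$, with $h'\le-cV$. So the restart \eqref{jump} can be performed $N$ times. We denote the resulting solution by $(\rho^\eta,u^\eta,h^\eta)$ and its impact times by $t_k^\eta$.

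\textit{Step 2. The limit of the trajectory.} Along a sequence $\eta\to0$, we have $t^\eta_k\to t_k$ and $h^\eta\to h$ uniformly. By \eqref{force}, \eqref{hint} and \eqref{Yint}, the functions $(h^\eta)''$ are equi-integrable. Hence the functions $(h^\eta)'$ are equicontinuous on each flight, up to its endpoints.

So \eqref{jump}, \eqref{ballistic} and the first bound in \eqref{boot} pass to the limit. Lemma \ref{Ltraj} also gives $h(t)\gtrsim V\min\{t-t_k,t_{k+1}-t\}$ on each flight, and $h(t_k)=0$ for $k\ge1$. This proves assertions 1) and 2).

\textit{Step 3. The limit of the gas.} On each flight, $\frac d{dt}E^\eta+\int\mathbb S(u^\eta):\na u^\eta dx=0$. At an impact the kinetic energy of the ball does not increase, and the velocity of the gas changes by $O(\eta)$ in $L^2$. Also $E^\eta(0)\to E(0)$. Therefore
\begin{equation}\label{en}
E^\eta(t)+\int_0^t\!\!\int\mathbb S(u^\eta):\na u^\eta\,dxds\le E(0)+o(1).
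\end{equation}
By Korn's inequality, along a subsequence $u^\eta\rightharpoonup u$ in $L^2_tH^1_0(\Omega)$, and $u=h'\e$ on the ball.

Consider a compact space-time cylinder in the limiting fluid region which avoids the times $t_k$ and the axis. There $\rho^\eta$ is bounded above and below by \eqref{rho}, and uniformly H\"older continuous in $x$ by \eqref{v1}. Moreover $\partial_t\rho^\eta$ is bounded in $L^\infty_tH^{-1}$. Hence a subsequence of $\rho^\eta$ converges uniformly on the cylinder.

By the momentum equation, $\rho^\eta u^\eta$ is compact in $C_tH^{-1}$ on the cylinder. Together with the weak convergence of $u^\eta$ in $L^2_tH^1$, this gives $u^\eta\to u$ in $L^2_{loc}$. By a diagonal argument, $\varrho^\eta\to\varrho$ and $u^\eta\to u$ almost everywhere in $\Omega\times(0,t_{N+1})$.

The densities are uniformly bounded, and $\sqrt{\varrho^\eta}u^\eta$ is bounded in $L^\infty_tL^2\cap L^2_tL^6\subset L^{10/3}$. Thus $(\varrho^\eta)^\gamma$, $\varrho^\eta u^\eta$ and $\varrho^\eta u^\eta\otimes u^\eta$ converge in $L^1$. The continuity equation passes to the limit, \eqref{en} gives the energy inequality, and \eqref{rho} gives \eqref{rhobound}. Since $\varrho\in L^\infty$ and $u\in L^2_tH^1_0$, the DiPerna-Lions theory \cite{DL} shows that $\varrho$ is renormalized and belongs to $C_tL^1$.

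\textit{Step 4. The momentum equation across the impacts.} Let $\varphi$ be a test function as in \eqref{weak}, extended by zero outside $\Omega$. For small $\eta$ it is a rigid field on $B_{h^\eta(t)}$ at every time. The horizontal force and the torque vanish by symmetry. So the approximate solution satisfies \eqref{weak}, with its own initial data, up to the terms
$$\sum_{k=1}^N\int_\Omega\varrho^\eta\big(u^\eta(t_k^\eta+)-u^\eta(t^\eta_k-)\big)\cdot\varphi(\cdot,t_k^\eta)\,dx.$$
The contribution of the gas is $O(\eta)$.

For $t$ near $t_k$, the field $\varphi(\cdot,t)$ is rigid on a fixed connected neighbourhood of $\overline{B_0}$. It also vanishes near the contact point $0\in\partial\Omega$, so it vanishes on that whole neighbourhood. Hence the contribution of the ball is zero for small $\eta$. Letting $\eta\to0$ we obtain \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
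Apply the construction with $N=1$, $\theta_*=1/2$ and $\theta_1=\theta$. The approximate solutions do not depend on $\theta$ before $t_1^\eta$. We first choose a sequence $\eta\to0$ along which they converge on the first flight. For each $\theta$ we then extract a further subsequence as above.

The limits have the data \eqref{data} and coincide up to $t_1$. By Theorem \ref{T1}, the second flight lasts $(2\theta V/g)(1+O(V^{1/400}))$. So all the limits exist up to $T=t_1+V/(2g)$. They are pairwise different, because $h'(t_1+)=-\theta h'(t_1-)$ and $h'(t_1-)\ne0$.
\end{proof}

\section*{Appendix}
We prove Lemma \ref{Llocal}. We use the following maximal regularity theorem \cite{DHP}. Consider a strongly parabolic second order system on a smooth bounded domain, with zero Dirichlet condition and with leading coefficients continuous on the closed space-time cylinder. For $1<p,p_1<\infty$, the norm of the solution in $L^{p_1}_tW^{2,p}\cap W^{1,p_1}_tL^p$ is bounded by the $L^{p_1}_tL^p$ norm of the right-hand side and the trace norm of the initial value.

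In Lagrangian coordinates put $X=y+\int_0^tu\,ds$ and $A=\na X$. Then $\rho=\rho_0/\det A$, and the system becomes
$$\rho_0u_t=\div\mathbb T-\rho_0g\e,\qquad Mh''=-Mg+\int_{\partial B_{h(0)}}\mathbb Tn\cdot\e\,dS,$$
where
$$\mathbb T=\big(\mu(\na uA^{-1}+A^{-T}\na u^T)+\lambda\operatorname{tr}(\na uA^{-1})I-\rho^\gamma I\big)\operatorname{cof}A.$$
The conditions \eqref{BC} hold on the fixed boundary.

\textit{Existence and uniqueness.} Let $u$ range over a fixed large ball of $L^6(0,\tau;W^{2,6})\cap W^{1,6}(0,\tau;L^6)$, with $u(0)=u_0$ and $u$ symmetric. We define $h$ by the second equation. We then solve
$$\rho_0u^*_t-Lu^*=\div(\mathbb T-\mathbb S(u))-\rho_0g\e,\qquad u^*(0)=u_0,$$
with the boundary values \eqref{BC}, which we lift by $h'(t)$ times a fixed smooth field.

The space $W^{1,6}$ is an algebra, and $\|A-I\|_{L^\infty_tW^{1,6}}\le\tau^{5/6}\|u\|_{L^6_tW^{2,6}}$. Moreover $\na u$ is bounded uniformly in $\tau$, and differences of gradients are bounded by differences in the solution norm. Hence the right-hand side and $h''$ are $O(\tau^{1/6})$ in $L^6$, and so are their Lipschitz constants with respect to $u$. For small $\tau$, the map $u\mapsto u^*$ is a contraction. The time $\tau$ depends only on the norms of the data, on $\inf\rho_0$, and on the distance between the ball and $\partial\Omega$.

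\textit{Continuation.} Suppose that the two conditions of the lemma hold on $[0,T^*)$. Then $A$ and $A^{-1}$ extend continuously to the closed cylinder, and the Lagrangian gradient $\na u$ belongs to $L^2_tL^\infty$. In non-divergence form, the momentum equation is strongly parabolic with continuous leading coefficients. Its right-hand side, including the lifting of the boundary values, is bounded pointwise by
$$C(1+\|\na u\|_\infty)(1+|\na A|)+C|\na\rho_0|.$$
Maximal regularity in $L^2_tL^6$ gives
$$\|\na A(t)\|_6^2\le C\|u\|^2_{L^2(0,t;W^{2,6})}\le C+C\int_0^t(1+\|\na u\|_\infty^2)\|\na A\|_6^2\,ds.$$
By Gr\"onwall's inequality, $\na A\in L^\infty_tL^6$ and hence $u\in L^\infty_tL^6$. We now use maximal regularity in $L^6_tL^6$, together with $\|\na u\|_\infty\le\epsilon\|u\|_{W^{2,6}}+C_\epsilon\|u\|_6$. This bounds $(\rho,u)$ in $W^{1,6}\times W^{5/3,6}$ up to $T^*$. So the solution extends beyond $T^*$. \qed

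\end{document}
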